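\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dens}{\overline{\operatorname{dens}}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cb}{\mathcal B}
\newcommand{\cf}{\mathcal F}
\newcommand{\cm}{\mathcal M}
\newcommand{\cs}{\mathcal S}
\newcommand{\cu}{\mathcal U}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}

\title[SRB measures and expanding times]{SRB measures for smooth diffeomorphisms with frequent expanding times}
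\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $C^\infty$ diffeomorphisms of compact manifolds of any dimension, with no invariant splitting. Suppose that, at a set of times of positive upper density along an orbit, some subspace is contracted in the past and a subspace of complementary dimension is contracted in the future. Contraction is measured by the norm of the product of the derivatives, instead of the product of their norms, and it may be arbitrarily slow. We prove that Lebesgue almost every such orbit is attracted to an SRB measure, and that finitely many measures suffice once the rates and the density are fixed. The condition is also necessary for the existence of an SRB measure. A version in finite smoothness contains the finiteness and covering theorem of Alves, Dias, Luzzatto and Pinheiro. Partially hyperbolic examples with $\dim E^{cu}=2$ show that the main theorem fails in every class $C^r$ with $r$ finite, and that the times must be common to all vectors of the subspace.
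\end{abstract}

\maketitle

\section{Introduction}

According to a conjecture of Palis \cite{Pal}, the statistics of almost every orbit of a typical dynamical system should be described by finitely many measures. Let $f$ be a diffeomorphism of a compact Riemannian manifold $M$ of dimension $d$, and let $\leb$ denote Lebesgue measure. The \emph{basin} $\cb(\mu)$ of an invariant probability measure $\mu$ consists of the points $x$ for which
\[
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(x)}\longrightarrow\mu
\]
in the weak$^*$ topology, and $\mu$ is \emph{physical} when $\leb(\cb(\mu))>0$. Viana \cite{Via} proposed that such measures should be detected by the growth of tangent vectors along Lebesgue typical orbits. In this paper we give a condition of this kind which requires no splitting and no exponential rate.

\subsection{SRB measures}
All our diffeomorphisms are at least $C^{1+}$, that is, their derivative is H\"older continuous. As in \cite{ADLP}, an \emph{SRB measure} is an ergodic invariant probability measure without zero Lyapunov exponents whose conditional measures on unstable manifolds are absolutely continuous. Its \emph{index} is the number of positive exponents. Index zero corresponds to an attracting periodic orbit.

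Call $y\in\supp\mu\cap\cb(\mu)$ \emph{typical} if it is Lyapunov regular, has the exponents of $\mu$, and visits some Pesin block with positive frequency. Let $\cb^s(\mu)$ be the union of the stable manifolds of the typical points. Then
\[
x\in\cb^s(\mu)\quad\Longrightarrow\quad x\in\cb(\mu)\ \text{ and }\ \omega(x)=\supp\mu .
\]
If $\mu$ is an SRB measure, $\cb^s(\mu)$ has positive Lebesgue measure \cite{PS}.

\subsection{Nonuniform expansion}
Let $K$ be a forward invariant compact set. A continuous invariant splitting $T_KM=E^{cs}\oplus E^{cu}$ is \emph{dominated} if, in some metric, $\|Df|_{E^{cs}_x}\|\,\|Df^{-1}|_{E^{cu}_{f(x)}}\|<1$ on $K$. If also $\|Df|_{E^{cs}}\|<1$, we write $E^{cs}=E^s$ and call $K$ \emph{partially hyperbolic}. For such $K$, Alves, Dias, Luzzatto and Pinheiro \cite[Theorem A]{ADLP} proved that finitely many transitive sets, each supporting an SRB measure, describe Lebesgue almost every $x\in K$ such that
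\begin{equation}\label{NUE}
\liminf_{n\to\infty}\frac1n\sum_{j=1}^{n}\log\|Df^{-1}|_{E^{cu}_{f^j(x)}}\|<-\epsilon ,
\end{equation}
where $\epsilon>0$ is fixed. This had been obtained with $\limsup$ in \cite{ABV}. Both proofs use \emph{hyperbolic times}, the integers $n$ for which
\begin{equation}\label{hyptime}
\prod_{i=n-j+1}^{n}\|Df^{-1}|_{E^{cu}_{f^i(x)}}\|\le e^{-\lambda j}\qquad\text{for all }1\le j\le n .
\end{equation}
By Pliss' lemma, \eqref{NUE} gives a positive lower bound for their upper density, with $\lambda=\epsilon/2$.

These conditions involve products of norms. It was asked in \cite{ADLP} whether it is enough to have positive Lyapunov exponents,
\begin{equation}\label{poslyap}
\limsup_{n\to\infty}\frac1n\log\|Df^n(x)v\|>\epsilon\qquad\text{for all }v\in E^{cu}_x\setminus\{0\},
\end{equation}
and it was conjectured there that \eqref{poslyap} implies \eqref{NUE} in a suitable metric. The answer is positive when $\dim E^{cu}=1$, but not in general: the recent counterexample \cite{Non} to Viana's conjecture has neither physical nor SRB measures.

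On the positive side, Burguet and Yang \cite{BY} allow an iterate of $f$ in \eqref{NUE} and treat some dominated splittings; see also \cite{Pin,BLT}. Without a splitting, there are criteria based on Lyapunov regularity \cite{Tsu,Ben} and on effective hyperbolicity \cite{CDP}. For $C^\infty$ surface diffeomorphisms a positive exponent is enough \cite{Bur,BCS}. The closest result to ours is due to Ben Ovadia and Burguet \cite{BB}. For $C^\infty$ diffeomorphisms in any dimension, they cover by basins of SRB measures almost all points at which
\begin{equation}\label{BBexp}
\lambda_k(x)=\sup_{p\ge1}\,\limsup_{n\to\infty}\frac1n\Big(\log\|\wedge^kDf^n(x)\|-\frac1p\sum_{j<n}\log^+\max_{i<k}\|\wedge^iDf^p(f^j(x))\|\Big)
\end{equation}
is positive and the last $d-k$ exponents are negative in a strong averaged sense.

\subsection{Expanding times}
A \emph{rate} is any sequence $b=(b_j)_{j\ge0}$ of positive numbers tending to zero. We say that $n$ is a \emph{$(k,b)$-expanding time} for $x$ if there is a $k$-dimensional subspace $F\subseteq T_{f^n(x)}M$ with
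\begin{equation}\label{exptime}
\|Df^{-j}|_F\|\le b_j\qquad\text{for all }0\le j\le n .
\end{equation}
The subspaces at different times need not be related. Given a second rate $a$ and $L\le\infty$, let $\Lambda_L(k,a)$ be the compact set of points $y$ for which some $(d-k)$-dimensional subspace $E\subseteq T_yM$ satisfies $\|Df^j|_E\|\le a_j$ for all integers $0\le j\le L$. Write $\dens$ for upper density. For $\theta>0$, let $H(k,a,b,\theta)$ be the set of points $x$ such that, for every finite $L$,
\begin{equation}\label{H}
\dens\big\{n:\ n\text{ is a $(k,b)$-expanding time for $x$ and }f^n(x)\in\Lambda_L(k,a)\big\}\ge\theta .
\end{equation}
This holds, for instance, if at a set of times $n$ of upper density $\theta$ we have $T_{f^n(x)}M=E\oplus F$ with $\dim F=k$, $\|Df^j|_E\|\le a_j$ and $\|Df^{-j}|_F\|\le b_j$ for $0\le j\le n$.

\begin{maintheorem}\label{thA}
Let $f:M\to M$ be a $C^\infty$ diffeomorphism.
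\begin{enumerate}
\item Given $0\le k\le d$, rates $a,b$ and $\theta>0$, there are finitely many SRB measures $\mu_1,\dots,\mu_\ell$ of index $k$ such that Lebesgue almost every $x\in H(k,a,b,\theta)$ belongs to some $\cb^s(\mu_i)$. In particular $x\in\cb(\mu_i)$, and $\omega(x)$ is the transitive set $\supp\mu_i$.
\item If $k=d-1\ge1$, item (1) still holds when the condition $f^n(x)\in\Lambda_L(k,a)$ is deleted from \eqref{H}.
\item Conversely, if $\mu$ is an SRB measure of index $k$, then every point of $\cb^s(\mu)$ belongs to some $H(k,a,b,\theta)$.
\end{enumerate}
\end{maintheorem}

Thus $f$ has an SRB measure if and only if one of the sets $H(k,a,b,\theta)$ has positive Lebesgue measure. The identity map shows that rates cannot be replaced by bounded sequences.

The points treated in \cite{BB} lie in countably many of our sets. Indeed, the least expansion on a $k$-plane is at least the Jacobian on it divided by the norm of the $(k-1)$th exterior power. So Pliss' lemma turns $\lambda_k(x)>\lambda>0$ into a positive upper density of expanding times with $b_j=Ce^{-\lambda j}$. Their second condition gives $d-k$ negative exponents almost everywhere for each limit of the empirical measures of $x$, and \eqref{H} follows. The finiteness in item (2) addresses a question raised in \cite[\S1.2.3]{BB}.

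\subsection{Partial hyperbolicity}
Consider the inequalities
\begin{equation}\label{record}
\|Df^{n-j}(x)v\|\le b_j\|Df^n(x)v\|\qquad\text{for all }0\le j\le n .
\end{equation}
Under \eqref{poslyap}, Pliss' lemma shows that each $v\in E^{cu}_x$ satisfies \eqref{record}, with $b_j=e^{-\epsilon j/2}$, at a set of times of definite upper density. For smooth maps, all that \eqref{poslyap} lacks is that these times be the same for all vectors.

\begin{maincorollary}\label{thB}
Let $f$ be a $C^\infty$ diffeomorphism and $K$ a partially hyperbolic set. Fix a rate $b$ and $\theta>0$. Let $H$ be the set of $x\in K$ such that the times $n$ at which \eqref{record} holds for every $v\in E^{cu}_x$ have upper density at least $\theta$. Then
\begin{enumerate}
\item there are SRB measures $\mu_1,\dots,\mu_\ell$ on $K$, with positive exponents along $E^{cu}$, such that Lebesgue almost every $x\in H$ has $x\in\cb(\mu_i)$ and $\omega(x)=\supp\mu_i$ for some $i$;
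\item there are a Riemannian metric and $\epsilon>0$ for which \eqref{NUE} holds, with a true limit, at Lebesgue almost every $x\in H$.
\end{enumerate}
\end{maincorollary}

\subsection{Finite smoothness}
Let $R(f)=\lim_n\frac1n\log\max_x\|Df^n(x)\|$.

\begin{maintheorem}\label{thC}
Let $f$ be a $C^r$ diffeomorphism, with $r>1$ real. Items (1) and (2) of Theorem~\ref{thA} hold in each of the following situations.
\begin{enumerate}
\item $b_j=Ce^{-\lambda j}$ with $\lambda>R(f)/r$.
\item $K$ is a forward invariant compact set with a dominated splitting, $k=\dim E^{cu}\ge1$, only points $x\in K$ are considered, and the expanding times in \eqref{H} are replaced by the hyperbolic times \eqref{hyptime} for a fixed $\lambda>0$.
\end{enumerate}
\end{maintheorem}

The second situation contains the finiteness and covering statements of \cite[Theorem A]{ADLP}, because a partially hyperbolic $K$ lies in some $\Lambda_\infty(k,a)$. In the first, $R(f)/r$ is the threshold found by Burguet on surfaces, and the examples announced in the introduction of \cite{Bur} show that it cannot be lowered. The threshold for \eqref{BBexp} in \cite{BB} is $\frac{3k^2}{r-1}\max\{R(f),R(f^{-1})\}$.

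\subsection{Sharpness}
One would like to have Corollary~\ref{thB} for $C^{1+}$ maps, or with times that depend on the vector. Both statements are false in the first dimension where they are not covered by \cite{ADLP}.

\begin{maintheorem}\label{thD}
In each of the two cases below there are a diffeomorphism $f$ of $S^4$, a partially hyperbolic set $K$ with $\dim E^{cu}=2$, and a set $H\subseteq K$ of positive Lebesgue measure, no point of which lies in the basin of an ergodic measure.
\begin{enumerate}
\item $f$ is $C^r$, for any prescribed finite $r$, and all points of $H$ satisfy the condition of Corollary~\ref{thB} for one exponential rate $b$ and one $\theta>0$.
\item $f$ is $C^\infty$, and $\frac1n\log\|Df^n(x)v\|$ converges to the same positive number for all $x\in H$ and all nonzero $v\in E^{cu}_x$.
\end{enumerate}
\end{maintheorem}

In \cite{Non} it is conjectured that, when $\dim E^{cu}=2$, positive exponents at almost every point of $M$ give a physical or SRB measure. Our set $H$ only has positive measure, so we do not decide that conjecture. Nor do we determine the best threshold in Theorem~\ref{thC}(1) within the partially hyperbolic class.

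Our strategy is to write the iterates of Lebesgue measure as exact averages of smooth densities on charts, which are allowed to be very thin and curved. We borrow from Yomdin \cite{Yom} the passage to Taylor polynomials, from \cite{Bur,BB} the use of trees of reparametrizations with bounded distortion and of their limits, and from Dolgopyat \cite{Dol} the martingale treatment of such densities. The two main new ingredients are Proposition~\ref{p.pliss}, a Pliss lemma for products of matrices, and Proposition~\ref{p.step}, which controls the size of a chart in each direction separately.

Section~\ref{s.rates} reduces arbitrary rates to exponential ones. In Section~\ref{s.constr} we build the charts, and in Section~\ref{s.size} we show that they are large at most expanding times. Section~\ref{s.srb} obtains SRB measures from frequent large charts. The proofs of Theorems~\ref{thA} and~\ref{thC} and of Corollary~\ref{thB} are completed in Section~\ref{s.proofs}, and Theorem~\ref{thD} is proved in Section~\ref{s.examples}.

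\section{Exponential rates}\label{s.rates}

In this section $f$ is any $C^1$ diffeomorphism.

\begin{Proposition}\label{p.pliss}
Given a rate $b$ and $\eta>0$, there is an exponential rate $b'_j=Ce^{-\delta j}$, depending only on $b$, $\eta$ and $d$, with the following property. For all $x$ and $k$, the $(k,b)$-expanding times for $x$ which are not $(k,b')$-expanding have upper density at most $\eta$.
\end{Proposition}

\begin{proof}
We may assume $k\ge1$. For $s\in\RR$ let $G_n^s$ be the symmetric operator on $T_{f^n(x)}M$ given by
\[
\langle G^s_nv,v\rangle=\sum_{j=0}^ne^{2sj}\|Df^{-j}v\|^2 .
\]
Let $\tau^s_{n,1}\ge\dots\ge\tau^s_{n,d}$ be the eigenvalues of its inverse. They lie in $(0,1)$ for $n\ge1$, and they decrease with $s$ by the min-max principle. We have $G_0^s=I$ and
$G_n^s-I=e^{2s}(Df^{-1})^*G^s_{n-1}Df^{-1}$. Taking determinants,
\[
\prod_{i=1}^d(1-\tau^s_{n,i})=e^{2sd}\,|\det Df^{-1}(f^n(x))|^2\,\frac{\det G^s_{n-1}}{\det G^s_n}.
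\]
Divide this identity for $s=\delta>0$ by the one for $s=-\delta$, take logarithms and sum over $n$. Since $\log\frac{1-u}{1-v}\ge v-u$ for $0\le u\le v<1$, we get
\begin{equation}\label{e.trace}
\sum_{n=1}^N\sum_{i=1}^d\big(\tau^{-\delta}_{n,i}-\tau^{\delta}_{n,i}\big)\le4d\delta N-\log\frac{\det G_N^{\delta}}{\det G_N^{-\delta}}\le4d\delta N .
\end{equation}
All terms on the left are nonnegative.

Put $B=\sum_{j\ge0}e^{-2\delta j}b_j^2$. As $b_j\to0$, we have $\delta B\to0$ when $\delta\to0$. Fix $\delta$ with $8d\delta B\le\eta$. At a $(k,b)$-expanding time the quadratic form of $G^{-\delta}_n$ is at most $B\|v\|^2$ on a $k$-plane, so $\tau^{-\delta}_{n,k}\ge1/B$. By \eqref{e.trace}, at most $\eta N$ of these times in $[1,N]$ have $\tau^\delta_{n,k}<1/(2B)$. At the others, the quadratic form of $G_n^\delta$ is at most $2B\|v\|^2$ on some $k$-plane $F'$. Hence $\|Df^{-j}|_{F'}\|\le\sqrt{2B}\,e^{-\delta j}$ for $0\le j\le n$.
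\end{proof}

\begin{Corollary}\label{c.neg}
For every invariant probability measure, almost every point of $\Lambda_\infty(k,a)$ has at least $d-k$ negative Lyapunov exponents.
\end{Corollary}

\begin{proof}
It is enough to consider an ergodic $\mu$ with $\mu(\Lambda_\infty(k,a))=2\eta>0$. If $f^{-n}(y)\in\Lambda_\infty(k,a)$, then $n$ is a $(d-k,a)$-expanding time for $y$ under $f^{-1}$. Proposition~\ref{p.pliss} gives an exponential rate $a'$ such that, for $\mu$ almost every $y$, the times $n$ with $f^{-n}(y)\in\Lambda_n(k,a')$ have upper density at least $\eta$. By Birkhoff's theorem, $\mu(\Lambda_L(k,a'))\ge\eta$ for all finite $L$. By compactness of the Grassmannian these sets decrease to $\Lambda_\infty(k,a')$, which therefore has positive measure.
\end{proof}

\section{Construction on a reference cube}\label{s.constr}

From now on $f$ is $C^r$ with $1<r<\infty$. Write $r=m+\beta$ with $m$ an integer and $0<\beta\le1$, and put $\alpha=\min\{1,r-1\}$. We embed $M$ isometrically in some $\RR^D$. Fix $1\le q\le d$ and let $Q=[0,1]^q$. We write $[\,\cdot\,]_\beta$ for the $\beta$-H\"older constant and, for a map $u$ defined on $Q$,
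\[
\|u\|_r=\max\big\{\|Du\|_\infty,\dots,\|D^mu\|_\infty,[D^mu]_\beta\big\}.
\]

\subsection{Subdivisions}
A \emph{subdivision} is a countable family of $C^1$ embeddings $\psi:Q\to Q$ whose images have disjoint interiors and cover almost all of $Q$, and such that
\begin{equation}\label{e.subdiv}
\|D\psi\|_\infty\le2^{-1/\alpha}\quad\text{and}\quad[\log|\det D\psi|]_\alpha\le1/2 .
\end{equation}
We obtain subdivisions from the following Whitney decomposition.

\begin{Lemma}\label{l.whitney}
Let $h:Q\to[0,\infty)$ be continuous, zero on $\partial Q$ and positive almost everywhere. Let $\Gamma:\{h>0\}\to\RR^q$ be a local $C^1$ diffeomorphism. Assume that $h\circ\phi$ is locally $1/(2\sqrt q)$-Lipschitz for every local inverse $\phi$ of $\Gamma$. Then $\{h>0\}$ is a countable union of cells $\phi(R)$ with disjoint interiors, where $R$ is a closed cube, $\phi$ is an inverse branch of $\Gamma$ on $R$, and the side $l$ of $R$ satisfies $h/4\le l\le h$ on $\phi(R)$.
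\end{Lemma}

\begin{proof}
Consider the cells $\phi(R)$ with $R$ dyadic, and call one admissible if $l\le h$ on it. Two cells with overlapping interiors are nested, by uniqueness of lifts. Let $h(t)>0$. The lift from $t$ of a segment of length at most $\sqrt q\,h(t)$ cannot leave the compact set $\{h\ge h(t)/2\}$. So the local inverse at $t$ extends to the ball of that radius, with values in that set. Thus $t$ belongs to an admissible cell with $h(t)/4<l\le h(t)/2$. The maximal admissible cells have the required properties.
\end{proof}

To each cell we associate the map $\psi:Q\to\phi(R)$ obtained by composing $\phi$ with the homothety of $Q$ onto $R$.

\begin{Proposition}\label{p.step}
There is $C_0=C_0(r,q,D)$ with the following property. If $u:Q\to\RR^D$ satisfies $\|u\|_r\le A$ with $A\ge1$, then there are a subdivision and numbers $\xi(\psi)\ge0$ such that
\begin{enumerate}
\item $\|u\circ\psi\|_r\le1$;
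\item $\|D\psi(s)^{-1}w\|\le A^{1/r}e^{\xi(\psi)}\max\{\|w\|,\|Du(\psi(s))w\|\}$ for all $s\in Q$ and $w\in\RR^q$;
\item $\sum_\psi\xi(\psi)^2\leb(\psi(Q))\le C_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Constants $C$ below depend only on $r,q,D$. Cut $Q$ into cubes of side $1/\lceil A^{1/r}\rceil$ and rescale each of them to $Q$. This costs a factor at most $2A^{1/r}$ in (2). So it is enough to prove the statement without the factor $A^{1/r}$, assuming only $[D^mu]_\beta\le1$. Then $\|u-P\|_r\le C$, where $P$ is a Taylor polynomial of degree $m$. We have no bound for the coefficients of $P$.

Let $\Phi(t)=(t,P(t))\in\RR^{q+D}$. The $q\times q$ minors of $D\Phi$ are polynomials of degree at most $qm$, indexed by sets $J$ of $q$ rows, and one of them equals $1$. Let $I$ index a minor with the largest supremum norm on $Q$, and let $\Delta_J$ be the $J$th minor divided by that norm. Then $\sup_Q|\Delta_I|=1$, and the coefficients of every $\Delta_J$ are bounded by $C$. Let $\Gamma$ be formed by the components of $\Phi$ indexed by $I$, and put
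\[
\tau(t)=\min\{|\Delta_I(t)|,\dist(t,\partial Q)\}.
\]
This function is $C$-Lipschitz, and $\Gamma$ is a local diffeomorphism on $\{\tau>0\}$.

Let $\phi$ be a local inverse of $\Gamma$. By Cramer's rule, each entry of $D(\Phi\circ\phi)$, and in particular of $D\phi$, is $0$ or $\pm(\Delta_J/\Delta_I)\circ\phi$. By induction, each partial derivative of order $j$ of $\Phi\circ\phi$ has the form $(T/\Delta_I^{2j-1})\circ\phi$, with $T$ a polynomial of bounded degree and coefficients. Moreover, $\log|\det D\phi|+\log|\Delta_I\circ\phi|$ is constant. Therefore, for $1\le j\le m+1$,
\begin{equation}\label{e.cramer}
\|D^j(\Phi\circ\phi)\|\le C(\tau\circ\phi)^{1-2j}\quad\text{and}\quad\|D\log|\det D\phi|\,\|\le C(\tau\circ\phi)^{-2}.
\end{equation}
The case $j=1$ shows that $\tau^2\circ\phi$ is locally $C$-Lipschitz. So Lemma~\ref{l.whitney} applies to $h=c\tau^2$ for a small constant $c>0$.

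Consider one of the resulting maps $\psi$. As $l\le c\tau^2$ on its image, \eqref{e.cramer} shows that the derivatives of orders $1,\dots,m+1$ of $\psi$ and $P\circ\psi$ are bounded by $Cc$. So is the derivative of $\log|\det D\psi|$. The chain rule gives $\|(u-P)\circ\psi\|_r\le Cc$. Fixing $c$ small, we obtain \eqref{e.subdiv} and (1). Next,
\[
\|D\psi^{-1}w\|=l^{-1}\|D\Gamma w\|\le l^{-1}\|D\Phi w\|\le Cl^{-1}\max\{\|w\|,\|Du\,w\|\},
\]
which is (2) with $\xi(\psi)=\log(C/l)$. Since $l\ge c\tau^2/4$ on the cell, the sum in (3) is at most $\int_Q(C+2|\log\tau|)^2$. Finally, the Remez inequality in several variables \cite{BG} says that a polynomial $\Delta$ of degree at most $qm$ with $\sup_Q|\Delta|=1$ satisfies $\leb\{t\in Q:|\Delta(t)|\le s\}\le4q\,s^{1/(qm)}$. Hence that integral is bounded by a constant.
\end{proof}

\subsection{Trees}
Let $g=f^p$ for some $p\ge1$, and put $A=2\max\|Dg\|$. A \emph{chart} is a map $\sigma:Q\to M\subset\RR^D$ with $\|\sigma\|_r\le\varepsilon$. We take $\varepsilon>0$ so small, depending on $p$, that
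\begin{equation}\label{e.eps}
\|g\circ\sigma\|_r\le A\varepsilon\quad\text{for every chart }\sigma .
\end{equation}
To see that this is possible, extend $g$ by composing with the nearest point projection onto $M$. In the chain rule, the terms $Dg\cdot D^j\sigma$ contribute at most $\max\|Dg\|\,\varepsilon+o(\varepsilon)$, and all the others contribute $o(\varepsilon)$.

A \emph{tree} starts from a chart $\sigma_0$ which is an embedding, called the \emph{root}. To each node $\sigma$ we assign a subdivision such that the maps $g\circ\sigma\circ\psi$ are charts, and these are the children of $\sigma$. By \eqref{e.eps}, Proposition~\ref{p.step} for $u=\varepsilon^{-1}g\circ\sigma$ always provides such a subdivision.

We regard $(Q,\leb)$ as a probability space. Almost every $t_0\in Q$ determines maps $\psi_n$ from the successive subdivisions, points $t_n\in Q$ and charts $\sigma_n$ with
\[
t_{n-1}=\psi_n(t_n),\qquad\sigma_n=g\circ\sigma_{n-1}\circ\psi_n,\qquad\sigma_n(t_n)=g^n(x),\quad\text{where }x=\sigma_0(t_0).
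\]
Let $\cf_n$ be the $\sigma$-algebra generated by $\psi_1,\dots,\psi_n$. Given $\cf_n$, the point $t_n$ has a density $\rho_n$ on $Q$, where $\rho_0=1$ and $\rho_n$ is proportional to $(\rho_{n-1}\circ\psi_n)|\det D\psi_n|$. From \eqref{e.subdiv} we get by induction
\begin{equation}\label{e.tree}
[\log\rho_n]_\alpha\le1\quad\text{and}\quad\|D(g^{-j}\circ\sigma_n)\|_\infty\le2^{-j}\varepsilon\quad\text{for }0\le j\le n .
\end{equation}
In particular $e^{-\sqrt q}\le\rho_n\le e^{\sqrt q}$.

\begin{Lemma}\label{l.loss}
Suppose that each subdivision in a tree carries numbers $\xi(\psi)\ge0$ satisfying item (3) of Proposition~\ref{p.step}, and put $\xi_n=\xi(\psi_n)$. There is $C_1=C_1(C_0,q)$ such that, for all $T>0$ and almost every $t_0$, we have
\begin{equation}\label{e.good}
\xi_{n-j+1}+\dots+\xi_n\le Tj\qquad\text{for all }1\le j\le n
\end{equation}
for every $n$ outside a set of upper density at most $C_1/T$.
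\end{Lemma}

\begin{proof}
We have $\EE(\xi_n^2\mid\cf_{n-1})\le e^{\sqrt q}C_0=:C_1^2$. The strong law for martingale differences of bounded variance gives $\limsup\frac1N\sum_{n\le N}\xi_n\le C_1$ almost surely. Working backwards from $N$, we can cover the integers $n\le N$ at which \eqref{e.good} fails by disjoint intervals on which the mean of $\xi$ exceeds $T$. So there are at most $T^{-1}\sum_{n\le N}\xi_n$ of them.
\end{proof}

\section{Size of the charts}\label{s.size}

Let $s_k(\cdot)$ denote the $k$th largest singular value of a linear map, with $s_0=\infty$. We treat the two situations of Theorem~\ref{thC} in turn. In both, the point is that $C_1$ does not depend on $p$.

\begin{Proposition}\label{p.size1}
Let $b_j=Ce^{-\lambda j}$ with $\lambda>R(f)/r$, and let $\eta>0$. There are $p$, $\varepsilon$, $c>0$ and finitely many trees with $q=d$, whose roots cover $M$, such that the following holds for almost every $t_0$ in each tree. Apart from a set of upper density at most $\eta$, every $n$ for which $[pn,pn+p)$ contains a $(k,b)$-expanding time for $x$ satisfies $s_k(D\sigma_n(t_n))\ge c$.
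\end{Proposition}

\begin{proof}
Let $2\gamma=\lambda-R(f)/r$. Choose $p$ with $A^{1/r}\le e^{(\lambda-\gamma)p}$ and $C_1/(\gamma p)\le\eta$. Cover $M$ by finitely many roots, and use Proposition~\ref{p.step} at every node. All the nodes are embeddings, so we may define a norm on $T_{g^n(x)}M$ by
\[
\|v\|_n=\varepsilon\|D\sigma_n(t_n)^{-1}v\| .
\]
Apply item (2) of Proposition~\ref{p.step} to $u=\varepsilon^{-1}g\circ\sigma_{n-1}$ and $w=D\sigma_{n-1}(t_{n-1})^{-1}Dg^{-1}v$. Since $Du\,w=v/\varepsilon$, we get
\[
\|v\|_n\le A^{1/r}e^{\xi_n}\max\{\|v\|,\|Dg^{-1}v\|_{n-1}\}.
\]
If $n$ satisfies \eqref{e.good} with $T=\gamma p$, iterating this inequality gives
\[
\|v\|_n\le C'\max_{0\le j\le n}e^{\lambda pj}\|Dg^{-j}v\| ,
\]
where $C'$ does not depend on $n$ or $t_0$. Suppose also that $pn+i$ is an expanding time with subspace $F$, for some $0\le i<p$. On $Df^{-i}F$ we have $\|Dg^{-j}v\|\le C\max\|Df\|^pe^{-\lambda pj}\|v\|$. So $\|v\|_n\le C''\|v\|$ on a $k$-plane, which gives $s_k(D\sigma_n(t_n))\ge\varepsilon/C''$. Lemma~\ref{l.loss} completes the proof.
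\end{proof}

\begin{Proposition}\label{p.size2}
In the situation of Theorem~\ref{thC}(2), let $\eta>0$. There are $p$, $\varepsilon$, $c>0$, finitely many smoothly foliated boxes covering $K$, and trees with $q=k$, such that each leaf is covered by finitely many roots and the following holds. For almost every $t_0$ with $x\in K$, the conclusion of Proposition~\ref{p.size1} is true for the hyperbolic times \eqref{hyptime}.
\end{Proposition}

\begin{proof}
We use the following consequences of domination; see \cite[Section 2]{ABV} and \cite{AP}. On a neighbourhood $V$ of $K$ there is a forward invariant cone field around $E^{cu}$, and there is $\delta_1>0$ such that, whenever $x\in K$ and $\dist(x,y)\le\delta_1$, we have $y\in V$ and
\begin{equation}\label{e.cone}
\|v\|\le e^{\lambda/2}\|Df^{-1}|_{E^{cu}_{f(x)}}\|\,\|Df(y)v\|
\end{equation}
for $v$ in the cone at $y$. Cover $K$ by finitely many boxes foliated by smooth $k$-disks tangent to the cones. As long as the iterates of a piece of one of these disks remain in $V$, their tangent planes are H\"older continuous along them, with uniform exponent and constant. Decreasing $r$, we may assume that this exponent is $\alpha$ and that $r=1+\alpha$.

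Write $J\sigma$ for the $k$-dimensional Jacobian of $\sigma$ and $\kappa(\sigma)=\min_Qs_k(D\sigma)$. Cover each leaf by small roots with $[\log J\sigma_0]_\alpha\le1/6$. If a node corresponds to a piece of the leaf disjoint from $K$, we use Proposition~\ref{p.step}. Now let $\sigma$ be a node of generation $n$ whose piece meets $K$, and assume inductively that $[\log J\sigma]_\alpha\le1/6$. We take $\varepsilon$ small in terms of $p$. Then the first $pn+p$ iterates of the piece have diameter at most $\delta_1$.

Put $u=g\circ\sigma$, and let $\Pi$ be the orthogonal projection of $\RR^D$ onto one tangent plane of $u(Q)$. For small $\varepsilon$, all tangent planes $T$ of $u(Q)$ satisfy $\|(\Pi|_T)^{-1}\|\le2$. Thus the local inverses of $\Gamma=\Pi\circ u$ have derivative at most $2/\kappa(u)$. Apply Lemma~\ref{l.whitney} with
\[
h(t)=c_0\min\{\varepsilon,\kappa(u)\}\dist(t,\partial Q),
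\]
where $c_0=c_0(k,\alpha)$ is small. Then $\|D\psi\|\le2c_0$, and the child $\sigma'=u\circ\psi$ has $D\sigma'=l\,(\Pi|_T)^{-1}$. The H\"older bound on the planes $T$ gives $\|\sigma'\|_r\le\varepsilon$ and $[\log J\sigma']_\alpha\le1/6$ for small $\varepsilon$. In the identity
\[
\log|\det D\psi|=\log J\sigma'-\log J\sigma\circ\psi-\log J(g|_{\sigma(Q)})\circ\sigma\circ\psi ,
\]
each term then has H\"older constant at most $1/6$. So we have a subdivision. Put $\xi(\psi)=\log(\min\{\varepsilon,\kappa(u)\}/l)$. On the cell it is at most $\log\big(4/(c_0\dist(t,\partial Q))\big)$. Hence Lemma~\ref{l.loss} applies, with $C_1$ independent of $p$. We fix $p$ with $4C_1/(\lambda p)\le\eta$.

Since $\kappa(\sigma')\ge l$, inequality \eqref{e.cone} gives, for $x\in K$,
\[
\frac1{\kappa(\sigma_n)}\le e^{\xi_n}\max\Big\{\frac1\varepsilon,\ \frac{e^{\lambda p/2}}{\kappa(\sigma_{n-1})}\prod_{i=pn-p+1}^{pn}\|Df^{-1}|_{E^{cu}_{f^i(x)}}\|\Big\}.
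\]
Suppose that $[pn,pn+p)$ contains a hyperbolic time and that \eqref{e.good} holds with $T=\lambda p/4$. Iterating, we find $1/\kappa(\sigma_n)\le C'\max\{1/\varepsilon,\,e^{-\lambda pn/4}/\kappa(\sigma_0)\}$, with $C'$ independent of the root. For large $n$ this gives $\kappa(\sigma_n)\ge\varepsilon/C'$.
\end{proof}

\section{SRB measures and their basins}\label{s.srb}

Fix $r,p,q,\varepsilon$ as in Section~\ref{s.constr}, an integer $0\le k\le q$, and $c,\theta>0$. Let $\Lambda_1\supseteq\Lambda_2\supseteq\cdots$ be compact subsets of $M$ with intersection $\Lambda$. We assume one of the following:
\begin{itemize}
\item[(a)] for every invariant probability measure, almost every point of $\Lambda$ has at least $d-k$ negative exponents;
\item[(b)] $k=d-1\ge1$.
\end{itemize}

\begin{Proposition}\label{p.srb}
There are finitely many SRB measures $\mu_1,\dots,\mu_\ell$ of index $k$ with the following property. In any tree, for almost every $t_0$ such that
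\begin{equation}\label{e.freq}
\dens\{n:\ g^n(x)\in\Lambda_L\text{ and }s_k(D\sigma_n(t_n))\ge c\}\ge\theta\quad\text{for all }L,
\end{equation}
the point $x$ belongs to some $\cb^s(\mu_i)$.
\end{Proposition}

We use the following classical facts about $C^{1+}$ diffeomorphisms.
\begin{itemize}
\item[(F$_1$)] For every invariant probability measure and almost every $y$, the set $W^u(y)$ of points exponentially asymptotic to $y$ in the past is an immersed manifold, whose dimension is the number of positive exponents. There is a measurable partition such that almost every atom lies in an unstable manifold and has interior in it. Almost every point with $d$ positive exponents is a repelling periodic point. See \cite{BP,LS}.
\item[(F$_2$)] Suppose that an invariant probability measure has absolutely continuous conditional measures on such a partition. If it has positive exponents, its entropy is positive \cite{LS}. If it has no zero exponents, it is a countable convex combination of SRB measures \cite{Led}, \cite[Chapter 13]{BP}.
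\item[(F$_3$)] Let $Y$ be a compact subset of a Pesin block of hyperbolic points of index $k$. The local stable disks of its points vary continuously in the $C^1$ topology. Let $\Delta$ be a $k$-disk transverse at $y\in Y$ to the stable disk of $y$. Near $y$, consider the holonomies along these stable disks between disks which are $C^1$ close to $\Delta$ and $C^{1+\alpha}$ bounded. They are absolutely continuous, with Jacobians uniformly bounded away from $0$ and $\infty$. See \cite{PS}, \cite[Chapter 8]{BP}.
\end{itemize}

\subsection{Limit measures}
Let $\cs$ be the set of pairs $(\sigma,\rho)$, where $\sigma$ is a chart and $\rho$ is a probability density on $Q$ with $[\log\rho]_\alpha\le1$. It is compact in the $C^1\times C^0$ topology. Define $\pi:\cs\times Q\to M$ by $\pi(\sigma,\rho,t)=\sigma(t)$. Let $\cm$ be the set of probability measures $\hat\nu$ on $\cs\times Q$ such that, writing $P_{\hat\nu}$ for the marginal on $\cs$,
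\begin{itemize}
\item[i)] $d\hat\nu=\rho(t)\,dt\,dP_{\hat\nu}(\sigma,\rho)$;
\item[ii)] $\pi_*\hat\nu$ is $g$-invariant;
\item[iii)] $\|D(g^{-j}\circ\sigma)\|_\infty\le2^{-j}\varepsilon$ for all $j\ge0$ and $(\sigma,\rho)\in\supp P_{\hat\nu}$.
\end{itemize}
Condition i) says that each continuous $\varphi$ has the same integral as the continuous function $\bar\varphi(\sigma,\rho)=\int\varphi(\sigma,\rho,t)\rho(t)\,dt$. So the three conditions are closed and $\cm$ is compact. The sets
\[
Z=\{(\sigma,\rho,t):\sigma(t)\in\Lambda,\ s_k(D\sigma(t))\ge c\}\quad\text{and}\quad\cm_\theta=\{\hat\nu\in\cm:\hat\nu(Z)\ge\theta\}
\]
are compact as well.

\begin{Lemma}\label{l.limit}
In any tree, for almost every $t_0$ satisfying \eqref{e.freq}, the measures $\frac1N\sum_{n<N}\delta_{(\sigma_n,\rho_n,t_n)}$ have an accumulation point in $\cm_\theta$.
\end{Lemma}

\begin{proof}
Every accumulation point satisfies ii), and it satisfies iii) by \eqref{e.tree}. For continuous $\varphi$, put $Y_n=\varphi(\sigma_n,\rho_n,t_n)-\bar\varphi(\sigma_n,\rho_n)$, so that $\EE(Y_n\mid\cf_n)=0$. Let $Y_n^j=\EE(Y_n\mid\cf_{n+j})$. On an atom of $\cf_{n+j}$, the point $t_n$ ranges over a set of diameter at most $2^{-j}\sqrt q$. Hence $Y^j_n\to Y_n$ as $j\to\infty$, uniformly in $n$ and $t_0$. Along each residue class of $n$ modulo $j$, the variables $Y_n^j$ are bounded martingale differences, so their averages tend to zero almost surely. The same is then true of $Y_n$. Using a countable dense set of functions $\varphi$, we see that almost surely all accumulation points satisfy i).

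Define $Z_L$ as $Z$, with $\Lambda_L$ in place of $\Lambda$. These compact sets decrease to $Z$. By \eqref{e.freq}, for each $L$ there is an accumulation point $\hat\nu_L$ with $\hat\nu_L(Z_L)\ge\theta$. Any limit of the $\hat\nu_L$ is again an accumulation point, and it gives mass at least $\theta$ to every $Z_L$.
\end{proof}

\begin{Lemma}\label{l.ac}
If $\hat\nu\in\cm_\theta$, then $\nu=\pi_*(\hat\nu|_Z)$ is absolutely continuous with respect to a countable convex combination of SRB measures of index $k$.
\end{Lemma}

\begin{proof}
The measure $\bar\mu=\frac1p\sum_{i<p}f^i_*\pi_*\hat\nu$ is $f$-invariant, and $\nu\le p\bar\mu$. For $\hat\nu$ almost every $(\sigma,\rho,t)\in Z$, the point $y=\sigma(t)$ is Lyapunov regular. By iii), the image of $D\sigma(t)$ is exponentially contracted in the past, and $\sigma(Q)\subseteq W^u(y)$. So $y$ has at least $k$ positive exponents. It has exactly $k$ almost surely. This is clear in case (a). In case (b), $\nu$ has no atoms because $D\sigma(t)\ne0$ on $Z$, and so it vanishes on the countable set of repelling periodic points. Thus $\nu$ is carried by an invariant Borel set $X$ of regular points which have exactly $k$ positive exponents and satisfy (F$_1$). In case (a) we may assume that they have no zero exponent.

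Call a Borel set $N\subseteq X$ \emph{$u$-null} if $N\cap W^u(y)$ has zero $k$-dimensional Hausdorff measure for every $y\in X$. Near a point where $D\sigma$ has rank at least $k$, the map $\sigma$ embeds the slices parallel to some coordinate $k$-plane. By i), Fubini's theorem and the inclusion $\sigma(Q)\subseteq W^u(y)$, the measure $\nu$ vanishes on $u$-null sets.

Countable unions and iterates of $u$-null sets are $u$-null. So there is an invariant $u$-null set $N$ of maximal $\bar\mu$ measure. Let $\mu'=\bar\mu|_{X\setminus N}$. It is invariant, it vanishes on all $u$-null sets, and $\nu\le p\mu'$. Disintegrate $\mu'$ along a partition as in (F$_1$). The singular parts of the conditional measures are carried by the points where their derivative with respect to leaf volume is infinite. This set meets each atom in a set of zero volume, and an unstable manifold contains only countably many atoms with interior. It is therefore $u$-null, up to a set of $\mu'$ measure zero. Hence the conditional measures are absolutely continuous.

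In case (b), suppose that the last exponent vanishes on a set of positive $\mu'$ measure. The restriction of $\mu'$ to that invariant set has positive entropy by (F$_2$), and zero entropy by Ruelle's inequality for $f^{-1}$. This is a contradiction. So in both cases $\mu'$ has no zero exponents, and (F$_2$) gives the result.
\end{proof}

\subsection{Covering by basins}

\begin{Lemma}\label{l.capture}
For each $\hat\nu\in\cm_\theta$ there are an SRB measure $\mu$ of index $k$, a compact set $W\subseteq\cb^s(\mu)$, an open set $\cu\subseteq\cs$ with $P_{\hat\nu}(\cu)>0$, and $c'>0$ such that
\[
\int_{\sigma^{-1}(W)}\rho\,dt\ge c'\qquad\text{for all }(\sigma,\rho)\in\cu .
\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{l.ac}, there are an SRB measure $\mu$ of index $k$ and a compact set $Y$ of typical points of $\mu$, inside one Pesin block, with $\nu(Y)>0$. Let $W$ be the union of their closed local stable disks. For some $(\sigma_*,\rho_*)\in\supp P_{\hat\nu}$, the set
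\[
T=\{t:\sigma_*(t)\in Y,\ s_k(D\sigma_*(t))\ge c\}
\]
has positive measure. Let $t_*$ be a density point of $T$ which lies in $T$ and in the interior of $Q$. By iii), the image of $D\sigma_*(t_*)$ is the unstable space of $\sigma_*(t_*)$. After permuting coordinates, we may assume that it is the image of $\RR^k\times\{0\}$.

Take a small box $U_1\times U_2\subset\RR^k\times\RR^{q-k}$ centred at $t_*$, and let $U_1'$ be the middle half of $U_1$. Let $\sigma$ be a chart sufficiently $C^1$ close to $\sigma_*$. For each $s\in U_2$, the stable holonomy sends $\sigma_*(T\cap(U'_1\times\{s\}))$ into $\sigma(U_1\times\{s\})\cap W$, and by (F$_3$) its Jacobian has a uniform lower bound. Integrating over $s$, we find that $\leb(\sigma^{-1}(W))$ is at least a fixed multiple of $\leb(T\cap(U_1'\times U_2))>0$. Since $\rho\ge e^{-\sqrt q}$, a small neighbourhood $\cu$ of $(\sigma_*,\rho_*)$ has the required property.
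\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.srb}]
If $\cu$ is open, then so is $\{\hat\nu:P_{\hat\nu}(\cu)>0\}$. As $\cm_\theta$ is compact, there are finitely many triples $(\mu_i,W_i,\cu_i)$ given by Lemma~\ref{l.capture} such that every $\hat\nu\in\cm_\theta$ has $P_{\hat\nu}(\cu_i)>0$ for some $i$. They do not depend on the tree. Let $c'$ be the least of their constants.

Let $\mathcal E$ be the event that the forward $g$-orbit of $x$ meets $\bigcup_iW_i$. By Lemma~\ref{l.limit}, for almost every $t_0$ satisfying \eqref{e.freq} we have $(\sigma_n,\rho_n)\in\bigcup_i\cu_i$ for infinitely many $n$. At these times $\EE(1_{\mathcal E}\mid\cf_n)\ge c'$. The $\cf_n$ generate the Borel sets modulo null sets, so these conditional expectations converge almost surely to $1_{\mathcal E}$. Therefore almost every such $t_0$ lies in $\mathcal E$. Since the sets $\cb^s(\mu_i)$ are invariant, the proposition follows.
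\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{thC}]
Apply Proposition~\ref{p.size1} or Proposition~\ref{p.size2} with $\eta=\theta/2$. Put $\Lambda_L=\bigcup_{0\le i<p}f^{-i}(\Lambda_L(k,a))$, so that assumption (a) holds by Corollary~\ref{c.neg}. For the statement in codimension one, put $\Lambda_L=M$ and use (b).

If a set of integers has upper density at least $\theta$, so does the set of $n$ for which $[pn,pn+p)$ meets it. Hence, for almost every $t_0$, condition \eqref{H} implies \eqref{e.freq} with $\theta/2$ in place of $\theta$. Proposition~\ref{p.srb} gives the conclusion at almost every point of each root. In the first situation the roots cover $M$. In the second we apply Fubini's theorem in each foliated box, to the Borel set of points whose forward $g$-orbit avoids $\bigcup_iW_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
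By Proposition~\ref{p.pliss}, we may replace $b$ by a rate $Ce^{-\delta j}$ if we replace $\theta$ by $\theta/2$. Items (1) and (2) then follow from Theorem~\ref{thC} with $r>\max\{1,R(f)/\delta\}$.

For item (3), let $x$ lie in the stable manifold of a typical point $y$. From some time $n_0$ on, $f^n(x)$ lies in the local stable disk of $f^n(y)$, inside the Lyapunov chart at that point; see \cite{BP}. In these charts, for some $\chi>0$, the derivative contracts the stable disks by $e^{-\chi}$, and it preserves a cone around the unstable space and expands it by $e^\chi$. The chart norms dominate a fixed multiple of the Riemannian norm, and they are uniformly equivalent to it over a Pesin block. Let $F$ be the image at time $n$ of a $k$-plane lying in the cone at time $n_0$, and let $E$ be tangent to the stable disk at $f^n(x)$. Whenever $f^n(y)$ belongs to a given block, we have $\|Df^j|_E\|\le Ce^{-\chi j}$ for all $j\ge0$, and $\|Df^{-j}|_F\|\le Ce^{-\chi j}$ for $j\le n-n_0$. Increasing $C$ extends the second bound to $j\le n$. Since $y$ visits some block with positive frequency, \eqref{H} holds.
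\end{proof}

\begin{proof}[Proof of Corollary~\ref{thB}]
Item (1) follows from Theorem~\ref{thA} with $k=\dim E^{cu}$, $F=E^{cu}$ and $E=E^s$, keeping only the measures whose basins meet $K$. They have index $k$, so their exponents along $E^{cu}$ are positive.

For item (2) we use Bochi's midpoint construction \cite{Boc}. For a continuous inner product $G$ on $E^{cu}$, put $\varphi_{G,N}(x)=\log\|(Df^N|_{E^{cu}_x})^{-1}\|_G$. By Kingman's theorem, if $N$ is a large power of $2$ then $\int\varphi_{G,N}\,d\mu_i<0$ for all $i$. Recall that the geometric mean $G_1\#G_2$ of two inner products is symmetric, monotone and homogeneous of degree $1/2$ in each argument, and that it commutes with pullback by isomorphisms. Let $G'=G\#(f^{N/2})^*G$. Since $(f^N)^*G\ge e^{-2\varphi_{G,N}}G$, we have
\[
(f^{N/2})^*G'=(f^{N/2})^*G\,\#\,(f^N)^*G\ge e^{-\varphi_{G,N}}G' .
\]
This says that $\varphi_{G',N/2}\le\varphi_{G,N}/2$. Repeating the step, we reach $G''$ with $\int\varphi_{G'',1}\,d\mu_i<0$ for all $i$. Extend $G''$ to a continuous Riemannian metric on $M$ and approximate it by a smooth one. The finitely many integrals stay negative, and they are the limits of the averages in \eqref{NUE} on the sets $K\cap\cb(\mu_i)$.
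\end{proof}

\section{Examples}\label{s.examples}

Here we prove Theorem~\ref{thD}. We guide a set of positive measure through a horseshoe by small perturbations, in the spirit of \cite{CV} and of the $C^r$ examples mentioned in \cite{Bur}. Fix an integer $r\ge2$. The construction has a parameter $\kappa$, equal to $1$ for item (1) and to $0$ for item (2).

\subsection{A map of the cylinder}
Let $\TT=\RR/\ZZ$ and $B=16$. For $0\le i\le4$ put $E_i(z)=Bz-3i$ and $J_i=E_i^{-1}([-1,1])$. These are disjoint subintervals of $(-1,1)$. Let $S$ be the diffeomorphism of $\TT$ defined by $\tan\pi S(x)=B^{-2r-3}\tan\pi x$. Let $N$ be the union of the annuli $\TT\times J_i$, $0\le i\le3$, and the rectangle $[-\frac14,\frac14]\times J_4$. Define a local diffeomorphism $h:N\to\TT\times\RR$ by
\[
h(x,z)=\begin{cases}
(x,\ E_0(z)),&z\in J_0,\\
(x-\kappa z,\ E_1(z)),&z\in J_1,\\
(B^6x,\ E_2(z)),&z\in J_2,\\
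(S(x),\ E_3(z)),&z\in J_3,\\
\big(E_4(z),\ \tan\pi x+\phi(E_4(z))\big),&z\in J_4 .
\end{cases}
\]
We now define $\phi$. The $n$th \emph{cycle} is the itinerary
\[
0^{2rn^2}\,1\,2^{n^2}\,3^{n^2}\,4,\qquad\text{of length }L_n=(2r+2)n^2+2 .
\]
The corresponding composition of the maps $E_i$ sends an interval onto $[-1,1]$ with slope $B^{L_n}$. Let $p_n$ be the point that it sends to the centre of $I_{n+1}$, where $I_n=[B^{-n},3B^{-n}]$. Then $|p_n|\le B^{-2rn^2}$. Put $\delta_n=B^{-2n^2-n-3}$. Take a smooth $1$-periodic function $\zeta_n$ with $|\zeta_n|\le\frac12$, with $\zeta_n(u)=u$ for $|u|\le\frac12-4^{-n}$, and with $j$th derivative $O(4^{nj})$ for each $j$. For $n\ge n_0$, with $n_0$ large, set
\[
\phi(x)=p_n+\kappa B^{-2rn^2}\delta_n\,\zeta_n(x/\delta_n)\qquad\text{on }I_n .
\]
Cut this function off inside $[B^{-n}/2,4B^{-n}]$ by a rescaled bump function, and let $\phi=0$ outside these disjoint intervals. The $n$th piece has $C^r$ norm at most $B^{-2n^2+O(n)}$. So $\phi$ is $C^r$, and it is $C^r$ small when $n_0$ is large. If $\kappa=0$, the same bound holds for every $C^j$ norm, and $\phi$ is $C^\infty$.

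\subsection{Orbits following the cycles}
Put $\varepsilon_n=B^{-(2r+3)(n-1)^2}$. At the start of the $n$th cycle we use coordinates $(X,W)\in I_n\times(\TT\setminus\{\frac12\})$ for the point
\[
(x,z)=(X,\ \phi(X)+\varepsilon_n\tan\pi W).
\]
Call this point \emph{good} if $|\tan\pi W|\le4^n$ and, in the case $\kappa=1$, also $\dist(X/\delta_n,\ZZ)<\frac12-4^{-n}$. Since $B^{L_n}\varepsilon_n=B^{-n^2+O(n)}$, the coordinate $z$ of a good point follows the $n$th cycle, and the maps $E_i$ send it to
\[
X'=2B^{-n-1}+\kappa B^{-n-1}\zeta_n(X/\delta_n)+B^{L_n}\varepsilon_n\tan\pi W\in I_{n+1}.
\]
At the end of the block $2^{n^2}$, the coordinate $x$ equals
\[
W'=\begin{cases}B^{6n^2}X,&\kappa=0,\\ -B^{(2r+6)n^2}(p_n+\varepsilon_n\tan\pi W),&\kappa=1 .\end{cases}
\]
For $\kappa=1$ we have used that $X-\delta_n\zeta_n(X/\delta_n)\in\delta_n\ZZ$ and that $B^{6n^2}\delta_n$ is an integer. If $|\tan\pi W'|\le4^{n+1}$, the last step of the cycle is defined, and the next cycle starts with coordinates $(X',W')$.

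\begin{Lemma}\label{l.positive}
The set $H_0$ of points which start the cycle $n_0$, and are good at the start of every cycle $n\ge n_0$, has positive area.
\end{Lemma}

\begin{proof}
Choose $(X_{n_0},W_{n_0})$ uniformly, and define $(X_n,W_n)$ by the formulas above. For $|A|\ge1$, a map $W\mapsto\gamma+A\tan\pi W$ sends Lebesgue measure to a Cauchy density with maximum less than $1$. Modulo $1$, this density is at most $2$. If $\kappa=1$, then $W_n\mapsto W_{n+1}$ has this form, with $|A|=B^{3n^2+O(n)}$. If $\kappa=0$, then $W_{n_0+1}$ is uniform and $W_n\mapsto W_{n+2}$ has this form, with $A=B^{5n^2+O(n)}$. In both cases $W_n$ has density at most $2^n$, so $|\tan\pi W_n|>4^n$ has probability at most $2^{-n}$.

Let $\kappa=1$ and fix $W_{n_0}$. The variable $X_{n_0}/\delta_{n_0}$ is uniform modulo $1$. While the orbit is good, $X_{n+1}/\delta_{n+1}$ is obtained modulo $1$ from $X_n/\delta_n$ by an affine map of $\TT$ with nonzero integer slope, and such maps preserve Lebesgue measure. So the probability that the orbit is good before the cycle $n$ and then violates the condition on $X_n$ is at most $2\cdot4^{-n}$. For large $n_0$, all these probabilities add up to less than $1$.
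\end{proof}

\begin{Lemma}\label{l.deriv}
Consider the orbit of a point of $H_0$.
\begin{enumerate}
\item If $\kappa=1$, there is a set of times $t$ of density $1/(8r+8)$ at which the inverse of the derivative of the last $j$ steps has norm at most $CB^{-j/(4r+4)}$, for all $j\le t$. Here $C$ does not depend on the point.
\item If $\kappa=0$, then $\frac1t\log\|Dh^tv\|\to\frac{5\log B}{4r+4}$ for every $v\neq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\kappa=1$, and let $t_n$ be the time at which the block $2^{n^2}$ ends. Pull back a unit vector from a time $t\in[t_n-n^2/4,t_n]$, with $n>n_0$. It shrinks by at least a factor $B$ at each step of that block, and arrives at its beginning as $(v_1,v_2)$ with
\[
|v_1|\le B^{-9n^2/2}\quad\text{and}\quad|v_2|\le B^{-3n^2/4}.
\]
One step earlier it is $(v_1+v_2/B,\,v_2/B)$, and at the start of the cycle it is $(v_1+v_2/B,\,B^{-2rn^2}v_2/B)$. At a good point $\phi'(X)=B^{-2rn^2}$. So one more step back gives
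\[
d(\tan\pi x)=-B^{-2rn^2}v_1\quad\text{and}\quad dz=(v_1+v_2/B)/B .
\]
Going back through the block $3^{(n-1)^2}$, the component $dz$ shrinks, while
\[
|dx|\le|d(\tan\pi x)|\le\varepsilon_n^{-1}B^{-2rn^2}|v_1|\le B^{-3n^2/2}.
\]
Thus the vector has norm at most $B^{-n^2/2}$ at all times from $t_{n-1}$ to the beginning of the block $2^{n^2}$. As $t-t_{n-1}\le(2r+2)n^2$, the bound in (1) holds with $C=1$ for $j\le t-t_{n-1}$. The time $t_{n-1}$ is of the same kind as $t$, so we can continue down to $t_{n_0}$. The constant $C$ accounts for the steps before $t_{n_0}$.

Let $\kappa=0$. The derivative of $(X,W)\mapsto(X',W')$ at a good point is antidiagonal, with entries $B^{6n^2}$ and $B^{-n^2+O(n)}$. So both singular values of the product up to the $n$th cycle are $B^{5n^3/6+O(n^2)}$, and the elapsed time is $(2r+2)n^3/3+O(n^2)$. The change of coordinates and an incomplete cycle contribute factors $B^{O(n^2)}$. This proves (2).
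\end{proof}

\subsection{The diffeomorphism}
Let $D$ be the closed unit disk of $\RR^2$, and let $\iota$ embed $\TT\times[-1,1]$ in the disk of radius $1/2$. For a smooth map $O:N\to\mathrm O(2)$ and small $\eta>0$, put
\[
f(w,y)=\big(h(w),\ \iota(w)+\eta\,O(w)y\big),\qquad(w,y)\in N\times D .
\]
We regard $\TT\times\RR^3$ as an open subset of $S^4$, and first take $\phi=0$. Distinct points with the same image under $h$ are a definite distance apart, so $f$ is an embedding when $\eta$ is small. Its domain is a tubular neighbourhood of the union of four circles and a point, and any two embeddings of this union in $S^4$ are isotopic. A reflection in $O$ changes the orientation of $f$ on a component, and a full turn of $O$ along a circle changes its normal framing by the generator of $\pi_1(\mathrm{SO}(3))=\ZZ/2$. So $O$ can be chosen to make $f$ isotopic to the inclusion. Then $f$ extends to a diffeomorphism of $S^4$, by the isotopy extension theorem \cite[Chapters 4 and 8]{Hir}. Inserting $\phi$, with $n_0$ large, is a $C^1$ small perturbation. We obtain a diffeomorphism which is $C^r$ if $\kappa=1$ and $C^\infty$ if $\kappa=0$.

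Let $K_0$ be the set of points whose forward $h$-orbit stays in $N$, and put $K=K_0\times D$ and $H=H_0\times D$. Then $K$ is compact and forward invariant, and $\leb(H)>0$ by Lemma~\ref{l.positive}. The bundle $E^s$ tangent to $D$ is contracted by $\eta$. The graph of a continuous field $L$ of linear maps $\RR^2\to\RR^2$ over $K$ is invariant when
\[
L\circ f=\big(D\iota+\eta\,(DO)y+\eta\,OL\big)Dh^{-1}.
\]
For any $L$, this formula defines a field on the closed set $f(K)$. Extend it to $K$ by Dugundji's linear extension operator, which has norm one. For small $\eta$ this procedure is a contraction, and its fixed point defines $E^{cu}$. The splitting $E^s\oplus E^{cu}$ is partially hyperbolic, and $Df|_{E^{cu}}$ is conjugate to $Dh$ by linear maps which are bounded together with their inverses. So Lemma~\ref{l.deriv} gives the properties of the derivative stated in Theorem~\ref{thD}.

Finally, let $z_i$ be the fixed point of $E_i$. Along the orbit of any point of $H$, the distribution of the coordinate $z$ converges to $(2r\delta_{z_0}+\delta_{z_2}+\delta_{z_3})/(2r+2)$. Every limit of the empirical measures therefore gives mass $r/(r+1)$ to the forward invariant set $K\cap\{z=z_0\}$, and so it is not ergodic. This completes the proof of Theorem~\ref{thD}.

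\end{document}
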